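\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[titletoc,title]{appendix}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\la}{\langle}
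\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Gross--Pitaevskii Vortices Follow the Point Vortex Flow for Exponentially Long Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Gross--Pitaevskii equation with Dirichlet data in any smooth, bounded, simply connected planar domain. For every $\alpha<1$ and every small $\e>0$ we construct a manifold of $N$-vortex states that is stable for times of order $\exp(\e^{-\alpha})$, unless the vortices approach each other or the boundary. On it the vortices obey a Hamiltonian perturbation of the point vortex system, up to an exponentially small error. As a consequence, nondegenerate periodic orbits, KAM tori and hyperbolic sets of the point vortex flow are followed by solutions for exponentially long times. The proof rests on the near conservation of the number of sound quanta. It uses no symmetry and no non-resonance condition on $\e$.
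\end{abstract}

\section{Introduction}
Let $\Omega\subset\bR^2\cong\bC$ be smooth, bounded and simply connected, and let $g:\partial\Omega\to\mathbb S^1$ be a smooth map of degree $n$. This paper concerns the long time behavior, for small fixed $\e>0$, of vortex solutions to the Gross--Pitaevskii (GP) equation
\begin{align}\label{GP}
iu_t=\Delta u+\frac{u(1-|u|^2)}{\e^2}\quad\text{in }\Omega\times\bR,\qquad u=g\quad\text{on }\partial\Omega\times\bR .
\end{align}
This basic model of a superfluid is the Hamiltonian flow $iu_t+E_\e'(u)=0$ of the Ginzburg--Landau energy
\[
E_\e(u)=\int_\Omega\frac{|\nabla u|^2}2+\frac{(1-|u|^2)^2}{4\e^2}\,dx .
\]
Data in $H^2_g:=\{u\in H^2(\Omega):u=g\text{ on }\partial\Omega\}$ give unique solutions in $C(\bR;H^2)\cap C^1(\bR;L^2)$, which conserve $E_\e$ and depend continuously on the data. This follows from the argument of \cite{BG}, after subtracting the harmonic extension of $g$.

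As $\e\to0$, the vortices of well prepared solutions move by the point vortex flow (PVF), $\dot a=F_0(a)$, whose Hamiltonian is the renormalized energy $W$ of \cite{BBH}. This was proved on bounded time intervals in \cite{CJ,LX,BJS}. Jerrard and Spirn \cite{JS} gave estimates at fixed $\e$, for Neumann conditions, which last for times of order $|\log\e|$. More recently, del Pino, Juneman and Musso \cite{DJM} constructed solutions in the plane with a precise asymptotic expansion on any bounded time interval.

Much less is known for longer times. Venkatraman \cite{V}, building on \cite{GS}, obtained solutions in the disc that follow a relative equilibrium of (PVF) for all time. These solutions rotate rigidly, and so they solve an elliptic equation. The case of general periodic orbits is recorded as open in \cite{Ge}. For the Euler equations, some non-rigid periodic orbits have been desingularized in \cite{HHM,HHR}.

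The obstacle is that moving vortices can lose energy to sound. The energy method bounds the rate of this loss by the sound energy already present, and Gronwall's lemma then stops at $t\sim|\log\e|$. In the plane the loss is expected to occur at a polynomial rate in $\e$ \cite{OS}. We show that in a bounded domain it can be exponentially slow, whatever the motion of the vortices.

Fix degrees $d_1,\dots,d_N\in\{\pm1\}$ with sum $n$, and let $\Omega^N_*$ be the set of $N$-tuples of distinct points of $\Omega$. For $b\in\Omega_*^N$ let $u_b$ be the canonical harmonic map, and set
\[
U^\e_b(x)=u_b(x)\prod_{j=1}^Nf\Big(\frac{|x-b_j|}\e\Big),
\]
where $f$ is the radial profile of the degree one vortex. These objects, and the symplectic form $\omega_0$ of (PVF), are recalled in Section \ref{sec:PVF}.

\begin{theorem}\label{thm:main}
Let $\cO$ be a smooth connected open set with compact closure in $\Omega^N_*$, let $0<\alpha<1$ and let $m\ge2$. There exist $q,\e_0>0$ such that the following holds for every $0<\e<\e_0$. On a neighborhood of $\overline\cO$ there are a continuous map $\cU_\e$ with values in $H^2_g$, an exact symplectic form $\omega_\e$, and a function $h_\e$ with Hamiltonian vector field $F_\e$, such that
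\begin{align}\label{close}
\begin{split}
\|\cU_\e(b)-U^\e_b\|_{H^1}&\le\e,\\
\|F_\e-F_0\|_{C^m}+\|\omega_\e-\omega_0\|_{C^m}+\|\nabla(h_\e-W)\|_{C^m}&\le\e^{1/3}.
\end{split}
\end{align}
Let $u$ solve \eqref{GP} with $u(0)\in H^2_g$, let $b_0\in\cO$, and suppose that
\[
\eta:=\|u(0)-\cU_\e(b_0)\|_{H^1}+\exp(-\e^{-\alpha})\le\e^q .
\]
Then there is a $C^1$ curve $b(t)$, with $|b(0)-b_0|\le\eta^{4/5}$, such that
\begin{align}\label{concl}
\|u(t)-\cU_\e(b(t))\|_{H^1}\le\eta^{4/5},\quad|\dot b-F_\e(b)|\le\eta,\quad|h_\e(b(t))-h_\e(b(0))|\le\eta
\end{align}
for all $|t|\le\eta^{-1/20}$, until $b(t)$ leaves $\cO$.
\end{theorem}

If the degrees are all equal to one, then $W\to+\infty$ at the boundary of $\Omega_*^N$ \cite[Chapter I]{BBH}. Taking $\cO$ to contain $\{W\le W(b_0)+1\}$, and increasing $\alpha$ slightly, we obtain a statement with no hypothesis on the orbit.

\begin{corollary}
Let $d_1=\dots=d_N=1$, $b_0\in\Omega_*^N$ and $\alpha<1$. For every small $\e$ there are a solution $u$ of \eqref{GP} and a curve $b(t)$ with $b(0)=b_0$ such that, for $|t|\le\exp(\e^{-\alpha})$,
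\[
\|u(t)-U^\e_{b(t)}\|_{H^1}\le2\e,\qquad|\dot b-F_0(b)|+|W(b(t))-W(b_0)|\le C\e^{1/3}.
\]
\end{corollary}

Because the errors in \eqref{concl} are exponentially small, we can also follow a single prescribed orbit during the whole time interval.

\begin{theorem}\label{thm:orbits}
Let $a(t)$ be a solution of (PVF), with arbitrary degrees $\pm1$, of one of the following kinds.
\begin{enumerate}
\item[(i)] It is non-constant and $T_0$-periodic, and every $T_0$-periodic solution of the linearized equation is a multiple of $\dot a$.
\item[(ii)] It lies on a smooth invariant $N$-torus with Diophantine linear flow that satisfies Kolmogorov's nondegeneracy condition.
\item[(iii)] It lies in a compact hyperbolic set, without equilibria, of the flow on a level of $W$.
\end{enumerate}
Let $\alpha<1$. For every small $\e$ there are a solution $u_\e$ of \eqref{GP} and a curve $b_\e$ such that, uniformly for $|t|\le\exp(\e^{-\alpha})$,
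\[
\|u_\e(t)-U^\e_{b_\e(t)}\|_{H^1}\le2\e,\qquad|b_\e(t)-a(\tau_\e(t))|\to0\quad\text{as }\e\to0 .
\]
In cases (i) and (ii), $\tau_\e(t)=t$. In case (iii), $\tau_\e(0)=0$ and $\tau'_\e\to1$ uniformly.
\end{theorem}

In particular $\det\nabla u_\e(t)-\pi\sum_jd_j\delta_{a_j(\tau_\e(t))}\to0$ in $W^{-1,1}(\Omega)$, uniformly on these time intervals. For a single vortex, case (i) covers almost every initial position, in every domain and for every $g$; see Proposition \ref{prop:examples}.

The proof has two parts. In Section \ref{sec:slow} we construct $\cU_\e$, with an exponentially small error, by an iteration in the spirit of Neishtadt \cite{N} and MacKay \cite{M}; see also \cite{KW}. The vortex core is crossed in a time of order $\e$, which is also the period of the slowest sound waves. The time scales therefore separate only in frames that move with the cores. We prove analyticity with respect to the frame, a device related to the parameter trick of \cite{A}. The quadratic form that appears in these frames is close to the functional used in \cite{DJM}.

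The main point is the stability of this manifold, proved in Section \ref{sec:stab}. An energy estimate would give only a polynomial lifespan, as in \cite{KW}. Exponential lifespans are classical for one fast degree of freedom \cite{GL}, and for fast oscillators with constant frequencies \cite{BGG,BaG}. Here infinitely many frequencies vary with the vortex positions and may cross. We give up on the sound energy and control the total number of sound quanta. The adiabatic invariance of particle number in a slowly varying background is familiar in physics \cite{P}. We define this number by a Hilbert transform in time, which avoids any diagonalization, and we show that it is conserved to exponential accuracy. Theorem \ref{thm:orbits} is deduced in Section \ref{sec:orbits}. Appendix \ref{app} contains the coercivity estimate and two facts on holomorphic maps.

\medskip
\underline{\textbf{Notation:}} We write $(z,w)=\operatorname{Re}(\bar zw)$ and $v^\perp=iv$, and
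\[
\la\phi,\phi'\ra=\int_\Omega(\phi,\phi'),\qquad\omega(\phi,\phi')=\la i\phi,\phi'\ra .
\]
Linear maps are real-linear. When we complexify, we regard $\bC$ as $\bR^2$. The derivative with respect to $b$ in the direction $v$ is $D[v]$, and $\partial_\nu$, $1\le\nu\le2N$, are the partial derivatives in $b$.

All estimates hold for small $\e$, uniformly for $b$ near $\overline\cO$. We write $A\lesssim B$ for $A\le CB$, and $A\preceq B$ for $A\le\e^{-C}B$. The constants $C$ never depend on $\e$ or $q$. A bound by $\e^{a-}$ means a bound by $C_\delta\e^{a-\delta}$ for every $\delta>0$. We fix $0<\kappa<\min\{\frac1{20m},\frac{1-\alpha}6\}$ and set
\begin{align}\label{params}
\sigma=1+\kappa,\quad\ell=\e^{2\kappa},\quad\Lambda=\e^{-1+3\kappa},\quad J=\lfloor\e^{-1+5\kappa}\rfloor,\quad\varrho=e^{-J/4}.
\end{align}
Thus $J^\sigma\le\e^\kappa\Lambda$ and $\varrho\le\eta^{10}$. A function $B(s)$ is \emph{Gevrey of size $M$} if $\|\partial_s^jB\|\le MC^jj!^\sigma$ for all $j\ge0$.

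\section{Renormalized Energy and the Point Vortex Flow}\label{sec:PVF}
Put $r_j=|x-b_j|$, $\theta_j=\arg(x-b_j)$ and $r=\min_jr_j$. The canonical harmonic map is $u_b=e^{i\theta}$, where $\theta-\sum_jd_j\theta_j$ is harmonic in $\Omega$ and $u_b=g$ on $\partial\Omega$. Near $b_j$ we write $\theta=d_j\theta_j+H_j$. The renormalized energy is real analytic, and $\nabla_{b_j}W=2\pi d_j\nabla H_j(b_j)^\perp$ by \cite[Chapter VIII]{BBH}. The point vortex field and its symplectic form are
\[
F_{0,j}(b)=-2\nabla H_j(b_j),\qquad\omega_0(v,v')=\pi\sum_jd_j\,v_j^\perp\cdot v_j',
\]
so that $\omega_0(F_0,\cdot)+dW=0$.

The profile $f$ solves $f''+f'/r-f/r^2+(1-f^2)f=0$ with $f(0)=0$ and $f(\infty)=1$. It satisfies $1-f(r)=\frac1{2r^2}+O(r^{-4})$, and this expansion may be differentiated.

\subsection{Examples of Nondegenerate Orbits}
\begin{proposition}\label{prop:examples}
(a) If $N=n=1$, then for any $\Omega$ and $g$ almost every orbit satisfies (i).

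(b) If $\Omega$ is the unit disc, $g(x)=x^2$ and $d_1=d_2=1$, then a set of positive measure of orbits satisfies (ii).
\end{proposition}
\begin{proof}
(a) Since $W$ is analytic and proper, almost every point lies in one of countably many maximal annuli of regular closed orbits. In each annulus the period $T_0$ is an analytic function of the energy, and (i) means that $T_0'\ne0$. It suffices to see that $T_0$ is not constant.

If $W\to\infty$ at the outer end of the annulus, this holds because $\int T_0\,dW$ is proportional to the area, which is finite. Otherwise the orbits accumulate at a critical point of $W$ while their diameters stay bounded below, and then $T_0\to\infty$.

(b) In this case, see \cite[Section 2]{V},
\[
W=-2\pi\log|b_1-b_2|-\pi\sum_{j,k}\log|1-\bar b_jb_k| .
\]
Let $c=(b_1+b_2)/2$ and $z=(b_1-b_2)/2$. Use the variables $I=|z|^2$ and $M=|c|^2+|z|^2$, which are conjugate to $\varphi=\arg z-\arg c$ and $\arg c$. Up to a constant, $W/\pi=-\log I+S(I,\varphi,M)$. Since $W$ is even in $z$, the function $S$ is analytic near $I=0$ for $0<M<1$, and $S(0,\varphi,M)=-4\log(1-M)$.

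Solve $Ie^{-S}=\mathrm{const}$ for $I$, and let $A$ be the mean of $I$ over $\varphi$. Then $(A,M)$ are action variables, and
\[
W/\pi=-\log A-4\log(1-M)+O(A),
\]
with a remainder analytic at $A=0$. The Hessian in $(A,M)$ is invertible for small $A$, so almost all of these tori satisfy (ii).
\end{proof}

The orbits in (b) describe a close pair of vortices that turn about each other while circling the disc. They are not relative equilibria.

\section{Approximate Solutions to Gross--Pitaevskii via Moving Frames}\label{sec:slow}
For a family $U(b)$ and a vector field $F(b)$ we consider the error $iDU[F]+E_\e'(U)$. We write $E'_\e(U+\phi)=E'_\e(U)+L_U\phi+\cN_U(\phi)$, where
\begin{align*}
L_U\phi&=-\Delta\phi-\e^{-2}(1-|U|^2)\phi+2\e^{-2}(U,\phi)U,\\
\cN_U(\phi)&=\e^{-2}\big(|\phi|^2U+2(U,\phi)\phi+|\phi|^2\phi\big).
\end{align*}
Choose $r_0>0$ such that, for $b$ near $\overline\cO$, the points $b_j$ are at distance more than $10r_0$ from each other and from $\partial\Omega$.

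\subsection{The First Approximation}
Let $\cH=\cH_b$ be the space $H^1_0(\Omega;\bC)$ with the norm
\[
\|\phi\|^2=\|\nabla\phi\|^2_{L^2}+\e^{-2}\|(u_b,\phi)\|^2_{L^2}.
\]
The dual norm with respect to $\la\cdot,\cdot\ra$ is $\|\cdot\|_*$. Write $\psi=\bar u_b\phi=\psi_1+i\psi_2$. By Sobolev's and H\"older's inequalities, $\|\phi\|$ controls $\psi$ in $L^p$ for $p<\infty$, and $\nabla\psi$ in $L^p$ for $p<2$. Moreover $\|\psi_1\|_{L^p}\lesssim\e^{2/p-}\|\phi\|$ for $p\ge2$. Since $(i\phi,\phi')=\psi_1\psi_2'-\psi_2\psi_1'$, we obtain
\begin{align}\label{basic}
\|i\phi\|_*\lesssim\e\|\phi\|,\qquad\|r^{-1}\phi\|_*\lesssim\|\phi\|,\qquad\|(r+\e)^{-2}\phi\|_*\lesssim\e^{0-}\|\phi\| .
\end{align}
For a vector field $Y$ let $\cY_Y=Y\cdot(\nabla-i\nabla\theta)+\frac12\dv Y$. Then
\begin{align}\label{transport}
\|i\cY_Y\phi\|_*\lesssim\e^{1-}\|Y\|_{C^1}\|\phi\| .
\end{align}
Indeed, an integration by parts gives
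\[
\int(iY\cdot\nabla\psi,\psi')=-\int\psi_1\dv(Y\psi_2')+\psi_1'\,Y\cdot\nabla\psi_2 ,
\]
and we use H\"older's inequality with $\psi_1,\psi_1'\in L^p$ for $p$ slightly above $2$.

Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,r_0]$ and to $0$ on $[2r_0,\infty)$. With $f_j=f(r_j/\e)$ and $\dot\theta=D\theta[F_0]$, define
\[
\rho=1-\sum_j\chi(r_j)(1-f_j),\qquad P_0=\sum_j\frac{\chi(r_j)}{r_j^2},\qquad G=|\nabla\theta|^2-\dot\theta-P_0 .
\]
By the definition of $F_0$, near $b_j$ we have
\[
G=2d_j\nabla\theta_j\cdot\big(\nabla H_j(x)-\nabla H_j(b_j)\big)+\text{a smooth function}.
\]
Hence $|\nabla^kG|\lesssim r^{-k}$ and $|\partial_\nu G|\lesssim r^{-1}$.

Let $\chi_\e$ be a product of fixed smooth functions of $r_j/\e$ and of $\dist(x,\partial\Omega)/\e$. We take it to vanish when one of these quantities is below $1$, and to equal $1$ when all exceed $2$. Set
\[
U_0=\rho\,u_b,\qquad\rho_1=\rho\big(1-\tfrac12\e^2\chi_\e G\big),\qquad U_1=\rho_1u_b .
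\]
These are smooth, and $U_0=U_1=g$ on $\partial\Omega$. Also
\begin{align}\label{U1U0}
\|U_1-U_b^\e\|_{H^1}\lesssim\e^{3/2},\qquad|\partial_\nu(U_1-U_0)|\lesssim\frac{\e^2}{r+\e}.
\end{align}
Next let $\mathbf A=\sum_j\chi(r_j)d_j\nabla\theta_j$, $\mathbf B=\nabla\theta-\mathbf A$ and $P=\e^{-2}\sum_j\chi(r_j)^2(1-f_j^2)$. Our model operator and constraints are
\[
\cL\phi=-(\nabla-i\mathbf B)^2\phi-P\phi+2\e^{-2}(U_0,\phi)U_0,\qquad\cC_\nu\phi=\e^{-1}\omega(\phi,\partial_\nu U_0).
\]
The coefficients of $\cL$ are smooth, and
\[
\la\cL\phi,\phi\ra=\int|\nabla\psi+i\mathbf A\psi|^2-P|\psi|^2+2\e^{-2}\rho^2\psi_1^2 .
\]

\begin{lemma}\label{lem:first}
Let $R_1=iDU_1[F_0]+E_\e'(U_1)$. Then
\[
\|R_1\|_*\lesssim\e^{3/2},\qquad\|(L_{U_1}-\dot\theta-\cL)\phi\|_*\lesssim\e^{1-}\|\phi\| .
\]
\end{lemma}
\begin{proof}
Let $\Sigma=\{\dist(x,\partial\Omega)<2\e\}$ and $\mu=\e^2(r+\e)^{-2}+\mathbf 1_\Sigma$. Denoting $D[F_0]$ by a dot, we have
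\[
\bar u_bR_1=i(\dot\rho_1-2\nabla\theta\cdot\nabla\rho_1)-\Delta\rho_1+(P_0+G)\rho_1-\e^{-2}(1-\rho_1^2)\rho_1 .
\]
Near $b_j$,
\[
\dot\rho-2\nabla\theta\cdot\nabla\rho=2\big(\nabla H_j(b_j)-\nabla H_j(x)\big)\cdot\nabla\rho=O(\mu).
\]
The quantity $-\Delta\rho+P_0\rho-\e^{-2}(1-\rho^2)\rho$ vanishes for $r\le r_0$ and is $O(\e^2)$ elsewhere. The correction $\rho_1-\rho$ contributes
\[
\e^{-2}(3\rho^2-1)(\rho_1-\rho)+O(\mu)=-G+O(\mu),
\]
which cancels $G\rho=G+O(\mu)$. So $|R_1|\lesssim\mu$. Since $\|\phi\|_{L^2(\Sigma)}\lesssim\e\|\phi\|$ and $|\Sigma|\lesssim\e$, the first estimate follows.

The quadratic form of the symmetric operator $L_{U_1}-\dot\theta-\cL$ is
\[
\int2\mathbf B\cdot(i\psi,\nabla\psi)+\mathfrak m|\psi|^2+2\e^{-2}(\rho_1^2-\rho^2)\psi_1^2,
\]
where
\[
\mathfrak m=G+\big[P_0-|\mathbf A|^2+P-\e^{-2}(1-\rho^2)\big]+\e^{-2}(\rho_1^2-\rho^2).
\]
The bracket vanishes for $r\le r_0$ and is $O(\e^2)$ elsewhere. Hence $\mathfrak m=G(1-\chi_\e\rho^2)+O(\e^2)=O(\mu)$. We conclude by \eqref{basic} and \eqref{transport}.
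\end{proof}

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:linear}
The maps $\cL:\cH\to\cH^*$ and $\cC:\cH\to\bR^{2N}$ have norms $\lesssim\e^{0-}$. Moreover
\begin{gather}
\omega(DU_0[v],DU_0[v'])=\omega_0(v,v')+O(\e|v||v'|),\label{sympl}\\
\|\phi\|^2\lesssim\e^{0-}\big(\la\cL\phi,\phi\ra+|\cC\phi|^2\big).\label{coercive}
\end{gather}
For $\ff\in\cH^*$ and $y\in\bR^{2N}$, the problem
\begin{align}\label{linear}
\cL w+iDU_0[c]=\ff,\qquad\cC w=y
\end{align}
has a unique solution $(w,c)\in\cH\times\bR^{2N}$, and $\|w\|+\e|c|\lesssim\e^{0-}(\|\ff\|_*+|y|)$.
\end{lemma}

We write $w=\cG(\ff,y)$ for the first component of this solution.

\subsection{Frames}
Let $\cX_b$ be the Banach space of $C^4$ vector fields $\xi$ on $\overline\Omega$ that equal a constant $\xi_j$ on each ball $B_{3r_0}(b_j)$ and vanish within distance $r_0$ of $\partial\Omega$. For small $\xi\in\cX_b$ put $\Phi=\mathrm{id}+\xi$ and $b^\xi=(b_j+\xi_j)_j$, and define
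\[
\cT_\xi\phi=(\det D\Phi)^{1/2}\,u_b\,(\bar u_{b^\xi}\phi)\circ\Phi .
\]
The factor $u_b\,(\bar u_{b^\xi}\circ\Phi)$ is $C^4$, because the singularities cancel. The map $\cT_\xi$ is unitary on $L^2$ and commutes with $i$. It and its inverse are uniformly bounded between $\cH_{b^\xi}$ and $\cH_b$, and on $H^2$.

The pull-back of a family of functions $w(b)$ is $\tilde w(\xi)=\cT_\xi w(b^\xi)$. Families of linear or multilinear maps are pulled back by conjugation. We say that a family is \emph{holomorphic of size $M$ on radius $s$} if, for each $b$, its pull-back extends holomorphically to the ball of radius $s$ in the complexification of $\cX_b$, and is bounded there by $M$.

All the explicit families introduced above are holomorphic of size $\e^{-C}$ on a fixed radius. To see this, note that the functions of $r_j/\e$ and $\theta_j$ near the vortices, and all the cutoffs, are unchanged by the pull-back. What remains is built from $D\Phi$, from $\theta$ away from the vortices, and from the $H_j$. These last functions are analytic in $b$ up to the boundary, and jointly analytic in $(x,b)$ in the interior. By Lemma \ref{lem:holo}(a), the bounds that we have proved for these families in terms of $\|\cdot\|$ and $\|\cdot\|_*$, as well as \eqref{sympl} and $L^2$ bounds, remain valid on a radius $c|\log\e|^{-2}$. By Cauchy's estimate and a Neumann series, the solution operator of \eqref{linear} is then holomorphic on radius $3\e^\kappa$, with the bound of Lemma \ref{lem:linear}.

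Let $\dot\xi\in\cX_b$ take the values $v=(v_j)$ at the vortices. Differentiating the definition of $\cT_\xi$ gives
\begin{align}\label{deriv}
\cT_\xi\big(Dw[v]-iD\theta[v]\,w\big)=D\tilde w[\dot\xi]-\cY_Y\tilde w,\qquad Y=(D\Phi)^{-1}\dot\xi .
\end{align}
The two terms of order $1/r$ in this identity cancel. Thus $\cT_\xi Dw[v]-D\tilde w[\dot\xi]$ is a first order operator with $C^2$ coefficients applied to $\tilde w$. We fix a Gevrey function $\chi_*$ of order $\sigma$, equal to $1$ on $B_{3r_0}(0)$ and supported in $B_{4r_0}(0)$. Given $v$, we may then take $\dot\xi=\sum_j\chi_*(x-b_j)v_j$.

\subsection{The Slow Manifold}
\begin{proposition}\label{prop:slow}
There is a family $\cU=U_1+w$, with $w\in H^2\cap H^1_0$, for which $\omega_\e=\cU^*\omega$ is symplectic and the following holds. Let $F_\e$ be the Hamiltonian field of $h_\e=E_\e\circ\cU$, and let $R=iD\cU[F_\e]+E_\e'(\cU)$. On radius $\e^\kappa$:
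\begin{itemize}
\item $w$ is holomorphic of size $\e^{3/2-}$ in $\cH$, and of size $\e^{-C}$ in $H^2$;
\item $\partial_\nu(\cU-U_0)$ is holomorphic of size $\e^{3/2-\kappa-}$ in $L^2$;
\item $F_\e-F_0$ is holomorphic of size $\e^{1/2-}$;
\item $R$ is holomorphic of size $\e^{-C}\varrho$ in $L^2$.
\end{itemize}
Moreover $\omega_\e$ is exact and \eqref{close} holds, with $\cU_\e=\cU$.
\end{proposition}
\begin{proof}
\textbf{Step 1:} We set up an iteration. For $\mathbf x=(w,c)$ and $F=F_0+c$, the error of the pair $(U_1+w,F)$ is $\cL w+iDU_0[c]+\cS(\mathbf x)$, where
\begin{align*}
\cS(\mathbf x)={}&R_1+iD(U_1-U_0)[c]+(L_{U_1}-\dot\theta-\cL)w-D\theta[c]\,w\\
&+i\big(Dw[F]-iD\theta[F]\,w\big)+\cN_{U_1}(w).
\end{align*}
Starting from $\mathbf x_0=0$, let $\mathbf x_{k+1}$ solve \eqref{linear} with $\ff=-\cS(\mathbf x_k)$ and $y=0$. This definition does not involve a frame. By \eqref{deriv} and induction, the pull-backs of the iterates are obtained by running the pulled-back iteration, which makes sense for complex $\xi$.

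Let $|\mathbf x|_s$ be the supremum of $\|\tilde w\|+\e|c|$ on radius $s\le3\e^\kappa$. Suppose that $|\mathbf x|_s,|\mathbf x'|_s\le\e^{4/3}$. We claim that on radius $s'<s$,
\begin{align}\label{Lip}
\|\cS(\mathbf x)-\cS(\mathbf x')\|_*\lesssim\e^{0-}\Big(\e^{1/3}+\frac\e{s-s'}\Big)|\mathbf x-\mathbf x'|_s .
\end{align}
The second and third terms of $\cS$ are linear, with norm $\e^{1-}$, by \eqref{U1U0} and Lemma \ref{lem:first}. The fourth is bilinear with norm $\lesssim\e^{-1}$, by \eqref{basic}.

In the quadratic part of $\la\cN_{U_1}(w),\phi\ra$, every term has a factor $(U_1,w)$ or $(U_1,\phi)$. We put that factor in $L^2$ and the other two in $L^4$, which gives a norm $\lesssim\e^{-1}$. The cubic part has norm $\lesssim\e^{-2}$. These nonlinear terms therefore have Lipschitz constant $\lesssim\e^{1/3}$.

For the remaining term we use \eqref{deriv}. By \eqref{basic}, \eqref{transport} and Cauchy's estimate,
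\[
\|iD\tilde w[\dot\xi]-i\cY_Y\tilde w\|_*\lesssim|F|\Big(\frac\e{s-s'}+\e^{1-}\Big)\sup_{\|\xi\|<s}\|\tilde w\| .
\]
This expression is bilinear in $(F,w)$, and \eqref{Lip} follows.

\textbf{Step 2:} We iterate, decreasing the radius from $3\e^\kappa$ by $\e^{1-\kappa}$ at each step. By Lemma \ref{lem:first}, $\mathbf x_1$ has size $\e^{3/2-}$. By \eqref{Lip}, each step multiplies the size of $\mathbf x_{k+1}-\mathbf x_k$ by at most $C\e^{\kappa-}\le e^{-1}$. In particular all iterates have size $\e^{3/2-}$. We stop after $J+1$ steps, when the radius still exceeds $2\e^\kappa$, and put $(w,c)=\mathbf x_{J+1}$.

The error is then $\cS(\mathbf x_{J+1})-\cS(\mathbf x_J)$. The terms of order $1/r$ in $\cS$ cancel, and $L_{U_1}-\cL$ is of first order. Hence $\cS$ is also Lipschitz into $L^2$, with constant $\e^{-C}$ and the same loss of radius. So the error has size $\e^{-C}e^{-J}$ in $L^2$. The principal part of the pulled-back $\cL$ is a small perturbation of $-\Delta$, so elliptic regularity in \eqref{linear} gives the $H^2$ bound. The bound on $\partial_\nu(\cU-U_0)$ follows from \eqref{U1U0}, \eqref{deriv} and Cauchy's estimate.

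\textbf{Step 3:} We make the vector field Hamiltonian. Since $\|\partial_\nu U_0\|_{L^2}\lesssim\e^{0-}$, \eqref{sympl} shows that $\omega_\e-\omega_0$ is holomorphic of size $C\e$. The form $\omega_\e$ has the primitive $\frac12\omega(\cU,d\cU)$.

Pairing the error with $\partial_\nu\cU$ gives $\omega_\e(F,e_\nu)+\partial_\nu h_\e$, where $e_\nu$ is the $\nu$th coordinate vector. Thus $F-F_\e$ is holomorphic of size $\e^{-C}e^{-J}$, and we may replace $F$ by $F_\e$. Finally, \eqref{close} follows from \eqref{U1U0}, Cauchy's estimates, the inequality $m\kappa<1/20$, and $dh_\e=-\omega_\e(F_\e,\cdot)$.
\end{proof}

Put $Z_\nu=\partial_\nu\cU\in H^1_0$. Returning to the fixed frame costs one space derivative for each derivative in $b$. Therefore $\cU$ is $C^j$ with values in $H^{2-j}$ for $j=0,1,2$, with norms $\preceq1$. Likewise $\|R\|_{L^2}+\|\partial_\nu R\|_{H^{-1}}\preceq\varrho$.

\section{Long Time Stability via an Adiabatic Invariant}\label{sec:stab}
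\textbf{Sketch of the ideas in the proof:} Write $u=\cU(b)+\phi$. In a moving frame, $\phi$ solves a linear Hamiltonian equation with slowly varying coefficients, up to negligible terms. The Hamiltonian is positive transversally to the manifold, and so $\phi$ has essentially no time frequencies below $\Lambda$. It therefore splits cleanly into positive and negative frequencies. The symplectic pairing of the two parts is almost conserved, and it controls the $L^2$ norm of $\phi$. The force exerted by $\phi$ on the vortices contains a factor $\|\phi\|_{L^2}$, at the price of a power of $\e$. The energy passed to $\phi$ can thus grow only polynomially in time.

\subsection{The Number of Sound Quanta}
Fix an even Gevrey function $\zeta$ of order $\sigma$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Set
\[
k(s)=\frac{\zeta(s)}s,\qquad\Gamma(s)=\zeta(s)e^{-Js^2}.
\]
In this subsection $b$ is fixed, and $s$ is time measured in units of $\ell$.

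\begin{proposition}\label{prop:number}
For $|s|\le2$ let $\cQ_s:\cH\to\cH^*$ be symmetric and let $\cC_s:\cH\to\bR^{2N}$ be linear. Assume that $\cQ_s-\cL$ and $\cC_s-\cC$ are Gevrey of size $\e^{\kappa/2}$. Let $\phi\in C([-2,2];\cH)\cap C^1([-2,2];L^2)$ satisfy
\begin{align}\label{lineq}
\ell^{-1}i\partial_s\phi+\cQ_s\phi=\ff,\qquad\cC_s\phi=y,
\end{align}
with $\|\phi\|\le\delta_1$ and $\|\ff\|_{L^2}+|y|\le\delta_2$, where $\varrho\delta_1\le\delta_2\le\delta_1$. For $|s|\le1$ define
\[
\fn(s)=\int k(s-s')\,\omega(\phi(s'),\phi(s))\,ds' .
\]
Then
\begin{gather}
|\fn(s)|\preceq\delta_1^2,\qquad|\fn(s)-\fn(0)|\preceq\delta_1\delta_2,\label{conserved}\\
\int\Gamma(s)^2\|\phi(s)\|^2_{L^2}\,ds\preceq|\fn(0)|+\delta_1\delta_2 .\label{positive}
\end{gather}
\end{proposition}
\begin{proof}
By \eqref{lineq},
\[
|\omega(\phi(s'),\phi(s))|=|\la i\phi(s')-i\phi(s),\phi(s)\ra|\preceq|s-s'|\,\delta_1^2 .
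\]
So the integral converges absolutely, and the first estimate holds.

\textbf{Step 1:} We show that $\phi$ has no low frequencies. Let $z:\bR\to\cH^*$ be smooth and supported in $[-2,2]$, and put $|z|_p=\max_{j\le p}\Lambda^{-j}\sup_s\|\partial_s^jz\|_*$. We claim that
\begin{align}\label{osc}
\Big|\int\la z,\phi\ra\,ds\Big|\preceq|z|_J\,\delta_2 .
\end{align}
Since $\phi=\cG(\cL\phi,\cC\phi)$, equation \eqref{lineq} gives
\[
\phi=B_s\phi+\partial_s(B'\phi)+\cG(\ff,y),
\]
where
\[
B_s\phi=-\cG\big((\cQ_s-\cL)\phi,(\cC_s-\cC)\phi\big),\qquad B'\phi=-\ell^{-1}\cG(i\phi,0).
\]
As operators on $\cH$, the family $B_s$ is Gevrey of size $\e^{\kappa/2-}$, and $\Lambda\|B'\|\lesssim\e^{\kappa-}$ by \eqref{basic}. With $\mathcal Dz=B_s^*z-B'^*\partial_sz$, an integration by parts yields
\begin{align}\label{ibp}
\int\la z,\phi\ra=\int\la\mathcal Dz,\phi\ra+\int\la z,\cG(\ff,y)\ra .
\end{align}
If $B$ is Gevrey of size $M$ and $p\le J+1$, Leibniz' rule gives
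\begin{align}\label{leibniz}
|Bz|_p\le M|z|_p\sum_{j\ge0}\big(CJ^\sigma/\Lambda\big)^j\le2M|z|_p .
\end{align}
Hence $|\mathcal Dz|_{p-1}\le e^{-1}|z|_p$ for $p\le J$. Applying \eqref{ibp} $J$ times bounds the left side of \eqref{osc} by $C|z|_J(e^{-J}\delta_1+\e^{0-}\delta_2)$. This proves the claim.

\textbf{Step 2:} We prove conservation. By \eqref{lineq} and the symmetry of $\cQ_s$,
\begin{align*}
\ell^{-1}\frac d{ds}\,\omega(\phi(s-\tau),\phi(s))={}&\la(\cQ_s-\cQ_{s-\tau})\phi(s),\phi(s-\tau)\ra\\
&+\la\ff(s-\tau),\phi(s)\ra-\la\ff(s),\phi(s-\tau)\ra .
\end{align*}
Multiply by $k(\tau)$ and integrate in $s$ and over $|\tau|>\tau_0$, and let $\tau_0\to0$. The truncated convolutions with $k$ are uniformly bounded on $L^2(\bR;L^2)$, so the last two terms contribute $O(\delta_1\delta_2)$.

For fixed $s$, the first term contributes $\int\la z(s'),\phi(s')\ra\,ds'$, where
\[
z(s')=\zeta(s-s')\,\frac{\cQ_s-\cQ_{s'}}{s-s'}\,\phi(s).
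\]
The difference quotient is an average of $\partial_s\cQ$, and so it is Gevrey. Thus $|z|_J\lesssim\delta_1$, and \eqref{osc} completes the proof of \eqref{conserved}.

\textbf{Step 3:} We localize in time. Let $v=\Gamma\phi$ and $I=\int\omega(k*v,v)\,ds$. Then
\[
I-\int\Gamma^2\fn\,ds=\int\Gamma(s)\int\zeta(s-s')\frac{\Gamma(s')-\Gamma(s)}{s-s'}\,\omega(\phi(s'),\phi(s))\,ds'\,ds .
\]
The $j$th derivative of $e^{-Js^2}$ is bounded by $(CJj)^{j/2}$, which is at most $\Lambda^j$ for $j\le J+1$. By \eqref{leibniz}, the inner integral is of the form \eqref{osc} with $|z|_J\lesssim\Lambda\delta_1$. Together with \eqref{conserved} this gives
\begin{align}\label{Iupper}
|I|\preceq|\fn(0)|+\delta_1\delta_2 .
\end{align}
The choice of a Gaussian gives a closed equation for $v$ on $\bR$:
\begin{align}\label{veq}
\ell^{-1}i\partial_sv+(\cL+\mathcal P_s)v=\ff_1,\qquad\cC v=\Gamma y-\zeta(s/2)(\cC_s-\cC)v .
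\end{align}
Here
\[
\mathcal P_s=\zeta(s/2)\big(\cQ_s-\cL+2J\ell^{-1}s\,i\big),\qquad\ff_1=\Gamma\ff+\ell^{-1}\zeta'e^{-Js^2}i\phi .
\]
We have $\|\ff_1\|_*\preceq\delta_2$, because $e^{-Js^2}\le\varrho$ on the support of $\zeta'$. By \eqref{basic} and \eqref{params}, $\mathcal P_s:\cH\to\cH^*$ has $C^1$ norm $\lesssim\e^{\kappa/2}$.

\textbf{Step 4:} We prove positivity. Let $\la D\ra=(1-\partial_s^2)^{1/2}$ and
\[
\|v\|_-=\|\la D\ra^{-1/2}v\|_{L^2(\bR;\cH)}.
\]
The Fourier transform of $k$ is $-\pi\sqrt{-1}\,\tau(1+\tau^2)^{-1/2}+O((1+|\tau|)^{-1})$. Hence, by \eqref{basic} and \eqref{veq},
\begin{align*}
I&=-\pi\int\la i\partial_sv,\la D\ra^{-1}v\ra+O(\e)\|v\|_-^2\\
&=\pi\ell\int\la(\cL+\mathcal P_s)v-\ff_1,\la D\ra^{-1}v\ra+O(\e)\|v\|^2_- .
\end{align*}
Multiplication by a $C^1$ function of $s$ is bounded on $H^{-1/2}(\bR)$, also for Hilbert space valued functions. So the term with $\mathcal P_s$ is $O(\e^{\kappa/2})\ell\|v\|_-^2$, and
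\[
\|\la D\ra^{-1/2}\cC v\|_{L^2}\lesssim\e^{\kappa/2}\|v\|_-+\delta_2 .
\]
Applying \eqref{coercive} to $\la D\ra^{-1/2}v$ at each time, we find
\[
I\ge\ell\e^{\kappa/4}\|v\|_-^2-\e^{-C}\delta_1\delta_2 .
\]
Finally, \eqref{veq} gives $\|\la D\ra^{1/2}iv\|_{L^2(\bR;\cH^*)}\preceq\|v\|_-+\delta_2$, and multiplication by $i$ has norm $\lesssim\e^{-1}$ on $\cH$. Therefore
\[
\int\|v\|_{L^2}^2\,ds=\int\la\la D\ra^{1/2}iv,\la D\ra^{-1/2}iv\ra\preceq\|v\|_-^2+\delta_2^2 .
\]
With \eqref{Iupper}, this proves \eqref{positive}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We take $\cU_\e=\cU$ from Proposition \ref{prop:slow} and treat positive times; negative times are handled in the same way. The exponent $q$ is chosen at the end.

\textbf{Step 1:} We introduce the modulation parameters. The derivative of the map $b\mapsto(\omega(u-\cU(b),Z_\nu(b)))_\nu$ is $-\omega_\e+O(\e^{-C}\|u-\cU(b)\|_{L^2})$. So if $\|u-\cU(b')\|_{L^2}$ is below a fixed power of $\e$, there is a locally unique $b$ such that
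\begin{align}\label{orth}
\omega(u-\cU(b),Z_\nu(b))=0\quad\text{for all }\nu,
\end{align}
and $|b-b'|\lesssim\max_\nu|\omega(u-\cU(b'),Z_\nu(b'))|$. Along a solution, this defines by continuation a $C^1$ curve $b(t)$. We write $\phi(t)=u(t)-\cU(b(t))$.

More generally, let $\beta(t)$ be any $C^1$ curve, and put $e=\dot\beta-F_\e(\beta)$ and $\phi_\beta=u-\cU(\beta)$. Then
\begin{align}\label{phieq}
i\partial_t\phi_\beta+L_\cU\phi_\beta=-\cN_\cU(\phi_\beta)-R-iD\cU[e].
\end{align}
Differentiating the definition of $R$ gives
\[
L_\cU Z_\nu=\partial_\nu R-iDZ_\nu[F_\e]-iD\cU[\partial_\nu F_\e].
\]
Hence $y_\nu=\omega(\phi_\beta,Z_\nu)$ satisfies
\begin{align}\label{yeq}
\begin{split}
\dot y_\nu+\partial_\nu F_\e\cdot y&+\omega_\e(e,e_\nu)-\omega(\phi_\beta,DZ_\nu[e])\\
&=-\la\cN_\cU(\phi_\beta)+R,Z_\nu\ra-\la\phi_\beta,\partial_\nu R\ra .
\end{split}
\end{align}
Since $\|\phi\|_{L^4}^2\lesssim\|\phi\|_{L^2}\|\phi\|_{H^1}$, the right side is $\preceq\|\phi_\beta\|_{L^2}\|\phi_\beta\|_{H^1}+\varrho$ whenever $\|\phi_\beta\|_{H^1}\le1$. For $\beta=b$ we have $y=0$, and so
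\begin{align}\label{force}
|\dot b-F_\e(b)|\preceq\|\phi\|_{L^2}\|\phi\|_{H^1}+\varrho .
\end{align}

\textbf{Step 2:} We pass to a moving frame. Fix $t_0$, and let $s=(t-t_0)/\ell$ range over an interval $|s|\le s_0\le10$. Call $\beta$ \emph{admissible} if it differs from an integral curve of $F_\e$ by a Gevrey function of $s$ of size $\e$. Integral curves of $F_\e$ are holomorphic for $|t-t_0|<c\e^\kappa$. So for admissible $\beta$, the function $\dot\beta-F_0(\beta)$ is Gevrey of size $C\e^\kappa$. Here the dot is $d/dt$.

Let $\Phi_{t,t_0}$ be the flow of the vector field $\sum_j\chi_*(x-\beta_j(t))\dot\beta_j(t)$, and let $\xi(s)=\Phi_{t,t_0}-\mathrm{id}$. Then $\xi(s)\in\cX_{\beta(t_0)}$ and $\beta(t)=\beta(t_0)^{\xi(s)}$. Flows of Gevrey vector fields are Gevrey, with uniform bounds \cite{Ko}. Hence $\xi$ is Gevrey of size $C\ell$.

Put $\cT_{t_0,t}=\cT_{\xi(s)}$ and $\tilde\phi(s)=\cT_{t_0,t}\phi_\beta(t)$. By \eqref{deriv} and \eqref{phieq}, $\tilde\phi$ solves \eqref{lineq} with
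\begin{gather*}
\cQ_s=\cT_{t_0,t}\big(L_\cU-D\theta[\dot\beta]\big)\cT_{t_0,t}^{-1}-i\cY_Y,\qquad(\cC_s\tilde\phi)_\nu=\e^{-1}\omega(\phi_\beta,Z_\nu),\\
\ff=-\cT_{t_0,t}\big(\cN_\cU(\phi_\beta)+R+iD\cU[e]\big).
\end{gather*}
We check that $\cQ_s-\cL$ and $\cC_s-\cC$ are Gevrey of size $\e^{\kappa/2}$. Write
\[
L_\cU-D\theta[\dot\beta]=\cL+(L_{U_1}-\dot\theta-\cL)+(L_\cU-L_{U_1})-D\theta[\dot\beta-F_0].
\]
By Lemma \ref{lem:holo}(b), the pull-back of the first term differs from $\cL$ by a Gevrey family of size $\e^{\kappa-}$. The second term has size $\e^{1-}$. The third has size $\e^{1/2-}$, by the bounds on $\cN_{U_1}$ used for \eqref{Lip}. The fourth has size $\e^{\kappa-}$ by \eqref{basic}, and $i\cY_Y$ has size $\e^{1-}$ by \eqref{transport}.

Similarly, $\cC_s$ is the pull-back of $\cC$ plus the pull-back of $\e^{-1}\omega(\cdot,\partial_\nu(\cU-U_0))$. The latter has size $\e^{1/2-\kappa-}$.

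\textbf{Step 3:} We prove an estimate for short times. There is a fixed $q_0$ such that, if $\|\phi(t_0)\|_{H^1}\le\delta$ with $\varrho^{1/2}\le\delta\le\e^{q_0}$, then $b(t)$ is defined for $|t-t_0|\le10\ell$ and
\begin{align}\label{short}
\|\phi(t)\|_{H^1}\preceq\delta\qquad\text{for }|t-t_0|\le10\ell .
\end{align}
Let $\beta$ be the integral curve of $F_\e$ with $\beta(t_0)=b(t_0)$, so that $e=0$. We work on an interval around $s=0$ on which $\|\tilde\phi\|\le\delta^{3/4}$. By \eqref{yeq}, $|\cC_s\tilde\phi|\preceq\delta^{3/2}$ there.

The equation for $\tilde\phi$ is Hamiltonian, with the time dependent Hamiltonian
\[
\mathcal E_s(\tilde\phi)=\tfrac12\la\cQ_s\tilde\phi,\tilde\phi\ra+\la R,\phi_\beta\ra+\e^{-2}\int(\cU,\phi_\beta)|\phi_\beta|^2+\tfrac14|\phi_\beta|^4,
\]
where $\phi_\beta=\cT_{t_0,t}^{-1}\tilde\phi$. Since $\tilde\phi\in C(H^2)\cap C^1(L^2)$, only the explicit dependence on $s$ contributes to the derivative. Thus
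\[
\Big|\frac d{ds}\mathcal E_s(\tilde\phi)\Big|\le C\e^{\kappa/2}\|\tilde\phi\|^2+\e^{-C}\delta^{9/4}.
\]
By \eqref{coercive} and Step 2,
\[
\sup\|\tilde\phi\|^2\le C\e^{\kappa/2-}\sup\|\tilde\phi\|^2+\e^{-C}\delta^2 .
\]
So $\|\tilde\phi\|\preceq\delta$. If $q_0$ is large, this improves the assumed bound, and it holds for $|s|\le10$ by continuity. Step 1 then gives \eqref{short}.

\textbf{Step 4:} We propagate the number of quanta. By Steps 1 and 3, $|b(0)-b_0|\preceq\eta$ and $\|\phi(t)\|_{H^1}\preceq\eta$ for $|t|\le10\ell$. Set
\[
\delta=\eta^{4/5},\qquad T=\eta^{-1/20}.
\]
Let $T_*\le T$ be maximal such that $b(t)\in\cO$ and $\|\phi(t)\|_{H^1}\le\delta$ on $[0,T_*)$. We may assume that $T_*\ge\ell$. By \eqref{short} and \eqref{force},
\[
\|\phi\|_{H^1}\preceq\delta,\qquad|\dot b-F_\e(b)|\preceq\delta^2\qquad\text{on }[-10\ell,T_*+10\ell].
\]

The curve $b$ need not be Gevrey, so we replace it by a nearby curve that is. For integers $-5\le p\le T_*/\ell+5$, let $\beta_p$ be the integral curve of $F_\e$ through $b(p\ell)$ at time $p\ell$. Let $\zeta_0$ be a Gevrey function supported in $[-1,1]$ with $\sum_p\zeta_0(\cdot-p)=1$, and define
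\[
\beta(t)=\sum_p\zeta_0(t/\ell-p)\,\beta_p(t).
\]
Since $DF_\e$ is bounded, Gronwall's lemma gives $|\beta_p-b|\preceq\delta^2$ for $|t-p\ell|\le4\ell$. It also shows that neighboring curves $\beta_p$ differ by $\preceq\delta^2$ on complex discs of radius $c\e^\kappa$. Hence $\beta$ is admissible on the window $|s|\le2$ around every $t_0\in[0,T_*]$. On these windows
\[
|\dot\beta-F_\e(\beta)|+\|\phi_\beta-\phi\|_{H^1}+|\omega(\phi_\beta,Z_\nu(\beta))|\preceq\delta^2 .
\]
So Proposition \ref{prop:number} applies in each window, with $\delta_1=\e^{-C}\delta$ and $\delta_2=\e^{-C}\delta^2$. For $t_0=0$ it also applies with $\delta_1=\e^{-C}\eta$.

The maps $\cT_{t_0,t}$ preserve $\omega$ and satisfy $\cT_{t_0,t'}=\cT_{t_0,t}\cT_{t,t'}$. Consequently the invariant of Proposition \ref{prop:number} does not depend on the window. In all of them it equals
\[
\fn(t)=\int k(\tau)\,\omega\big(\cT_{t,t-\ell\tau}\,\phi_\beta(t-\ell\tau),\phi_\beta(t)\big)\,d\tau .
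\]
Summing \eqref{conserved} over consecutive windows, we get
\[
|\fn(t)|\preceq\eta^2+T\delta^3\preceq\eta^2\qquad\text{on }[0,T_*].
\]
Now $\Gamma\gtrsim1$ for $|s|\le J^{-1/2}$, and the center $t_0$ of the window is arbitrary. So \eqref{positive} gives, for every interval $\mathcal I\subset[0,T_*]$ of length $\ell$,
\begin{align}\label{L2}
\int_{\mathcal I}\|\phi(t)\|^2_{L^2}\,dt\preceq\eta^2 .
\end{align}

\textbf{Step 5:} We recover the $H^1$ norm. Since $F_\e$ conserves $h_\e$, \eqref{force} and \eqref{L2} imply
\begin{align}\label{hcons}
|h_\e(b(t))-h_\e(b(0))|\preceq T(\eta\delta+\varrho)\preceq\eta^{7/4}\qquad\text{on }[0,T_*].
\end{align}
By \eqref{orth}, $\la E_\e'(\cU),\phi\ra=\la R,\phi\ra$. Therefore
\[
E_\e(u)=h_\e(b)+\tfrac12\|\nabla\phi\|^2_{L^2}+O\big(\e^{-C}(\|\phi\|^2_{L^2}+\delta^3+\varrho)\big).
\]
Conservation of $E_\e$ and \eqref{hcons} now yield
\[
\|\phi(t)\|_{H^1}^2\preceq\|\phi(t)\|^2_{L^2}+\eta^{7/4}.
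\]
By \eqref{L2}, every interval of length $\ell$ in $[0,T_*]$ contains a time at which $\|\phi\|_{H^1}\preceq\eta^{7/8}$. By \eqref{short}, the same bound holds on all of $[0,T_*]$.

Since $\frac78>\frac45$ and $\eta\le\e^q$, we may fix $q$ so large that this bound is less than $\delta/2$. Hence either $T_*=T$, or $b$ leaves $\cO$ at time $T_*$. The other two estimates in \eqref{concl} follow from \eqref{force} and \eqref{hcons}. \qed

\section{Following a Given Orbit via Brouwer's Theorem}\label{sec:orbits}
To prove Theorem \ref{thm:orbits}, choose $\cO$ containing the closure of the orbit, or the torus, or the hyperbolic set. Apply Theorem \ref{thm:main} with an exponent $\alpha'\in(\alpha,1)$ and with $m$ large. Set
\[
\eta=\exp(-\e^{-\alpha'}),\qquad T=\exp(\e^{-\alpha}).
\]
Then $T^p\le\eta^{-1/20}$ for each fixed $p$ and small $\e$. The following lemma selects the initial position so as to suppress the unstable directions of the finite dimensional flow.

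\begin{lemma}\label{lem:shadow}
Let $\beta$ be an integral curve of $F_\e$ in a fixed compact subset of $\cO$. Suppose that $\frac d{dt}-DF_\e(\beta)$ has a right inverse $\mathcal R$ on $C([-T,T];\bR^{2N})$ of norm at most $CT^p$, with $C,p$ independent of $\e$. Then there is $b_0$ such that the solution with $u(0)=\cU_\e(b_0)$ satisfies \eqref{concl} and $|b(t)-\beta(t)|\le\eta^{2/3}$ for $|t|\le T$.
\end{lemma}
\begin{proof}
Let $\delta=\eta^{2/3}$. For $|x|\le\delta$ take $b_0=\beta(0)+x$, and put $y(t)=b(t)-\beta(t)$. By \eqref{orth}, $y(0)=x$. As long as $|y|\le3\delta$, Theorem \ref{thm:main} gives
\[
|\dot y-DF_\e(\beta)y|\le\eta+C\delta^2\le2\eta .
\]
Let $\chi_0:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\ff_x(t)=\chi_0\Big(\delta^{-1}\max_{t'\text{ between $0$ and $t$}}|y(t')|\Big)\,\big(\dot y-DF_\e(\beta)y\big)(t),
\]
extended by zero once $|y|$ has reached $2\delta$.

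By \eqref{orth}, \eqref{yeq} and continuous dependence on the data, the map $x\mapsto\ff_x$ is continuous into $C([-T,T])$. Also $|\mathcal R\ff_x|\le2CT^p\eta\le\delta/2$. By Brouwer's theorem there is an $x$ with $x=(\mathcal R\ff_x)(0)$.

For this $x$, the functions $y$ and $\mathcal R\ff_x$ solve the same linear initial value problem as long as $|y|\le\delta$. So they coincide, and $|y|$ never reaches $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
By Lemma \ref{lem:shadow} and \eqref{close}, it suffices in each case to find an orbit $\beta$ of $F_\e$ close to $a\circ\tau_\e$, together with a right inverse.

\emph{Case (i).} We solve
\[
\dot\beta=F_\e(\beta)+\lambda\nabla h_\e(\beta),\qquad\int_0^{T_0}(\beta-a)\cdot\dot a\,dt=0
\]
for a $T_0$-periodic curve $\beta$ and $\lambda\in\bR$. The linearization of the limiting problem at $(a,0)$ is Fredholm of index zero. It is also injective. Indeed, pairing with the solution $\nabla W(a(t))$ of the adjoint equation shows that the variation of $\lambda$ vanishes, and hypothesis (i) does the rest. By \eqref{close} and the implicit function theorem, there is a solution with $|\beta-a|\lesssim\e^{1/3}$. Since $\frac d{dt}h_\e(\beta)=\lambda|\nabla h_\e|^2$, periodicity forces $\lambda=0$.

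Inverting the linearized operator amounts to solving a recurrence $y_{k+1}=My_k+\ff_k$ over $O(T)$ periods, where $M$ is the monodromy matrix. Put $M$ in triangular form by a unitary change of basis, and solve the scalar recurrences one after another. Solve forward if the eigenvalue has modulus at most one, and backward otherwise. Each costs a factor $CT$. Taking real parts, we get $\|\mathcal R\|\lesssim T^{2N}$.

\emph{Case (ii).} The form $\omega_\e-\omega_0$ is exact and small, so it has a small primitive on a tubular neighborhood of the torus. Moser's deformation argument gives a diffeomorphism, close to the identity in $C^{m-2}$, that turns $\omega_\e$ into $\omega_0$ near the torus.

We now use the KAM theorem in finite differentiability \cite{S}. It states that a nondegenerate Diophantine torus persists under every perturbation of the Hamiltonian that is small in a sufficiently high $C^k$ norm. The perturbed torus is Lagrangian, has the same frequencies, and its embedding is $C^1$ close to the original one. For large $m$ this yields an orbit $\beta$ with $\sup_t|\beta-a|\to0$.

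The derivatives of the embedding are $N$ bounded, uniformly independent solutions of the linearized equation, and they span a Lagrangian subspace. Their $\omega_\e$-pairings with any other solution are constant. So the normal part of every solution is bounded, and the tangential part grows at most linearly. Solving from $t=0$ gives $\|\mathcal R\|\lesssim T^2$.

\emph{Case (iii).} Near the hyperbolic set, the level of $h_\e$ through $a(0)$ and the flow on it are $C^1$ close to those of $W$. We use the structural stability of hyperbolic sets \cite[Theorem 18.2.3]{KH}. It provides a nearby uniformly hyperbolic set for the perturbed flow, and an orbit equivalence close to the identity whose time change has derivative close to one. This gives $\beta$ and $\tau_\e$.

For a solution of $\dot y-DF_\e(\beta)y=\ff$ we have $\frac d{dt}\,dh_\e(y)=dh_\e(\ff)$. So the component transversal to the level can be chosen of size $O(T)\|\ff\|_\infty$. The stable and unstable components are then solved for, forward and backward respectively, with the same bound. The component along the flow needs one more integration. Hence $\|\mathcal R\|\lesssim T^2$.
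\end{proof}

\begin{remark}
The data in Theorem \ref{thm:main} must be prepared to order $\e^q$, which is much more than is required in \cite{JS}. Within this class the lifespan is a power of the inverse distance to the manifold, up to the exponential threshold. We have not optimized $q$ or the exponent $1/20$.

We do not obtain infinite times, as \cite{V} does for relative equilibria. The lowest sound frequency is of order $1/\e$, so we expect $\alpha=1$ to be the limit of any result of this generality, but we do not prove this.
\end{remark}

\begin{appendices}
\section{Some Technical Lemmas}\label{app}
Let $V=f(|x|)e^{\pm i\arg x}$ be the planar vortex, and let
\[
B(\phi)=\int_{\bR^2}|\nabla\phi|^2-(1-f^2)|\phi|^2+2(V,\phi)^2 .
\]
We use the following result of Chiron and Pacherie \cite[Proposition 1.3]{CP}, which builds on \cite{DFK}. There is $R_*>5$ with the following property. Suppose that $\phi=V\Psi\in C_c^\infty(\bR^2\setminus\{0\})$ satisfies
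\begin{align}\label{localorth}
\int_{B_{R_*}(0)}(\partial_{x_k}V,\phi)=0,\qquad k=1,2,
\end{align}
and that $\operatorname{Im}\Psi$ has mean zero on $\{R_*/2<|x|<R_*\}$. Then
\[
B(\phi)\gtrsim\|\phi\|^2_{H^1(B_{10}(0))}+\int_{|x|>5}|\nabla\Psi|^2+(\operatorname{Re}\Psi)^2 .
\]
By density this extends to compactly supported $\phi\in H^1$.

The condition on $\operatorname{Im}\Psi$ can be removed. Subtract $icV\tilde\chi$ from $\phi$, where $c$ is the mean in question and $\tilde\chi$ is a logarithmic cutoff equal to $1$ on a large ball containing the support of $\phi$. This preserves \eqref{localorth}. It changes $B(\phi)$ by $c^2\int f^2|\nabla\tilde\chi|^2$, which is arbitrarily small. So \eqref{localorth} alone implies
\begin{align}\label{planar}
B(\phi)\gtrsim\inf_{c\in\bR}\|\phi-icV\|^2_{H^1(B_{10}(0))}+\int_{|x|>5}|\nabla\Psi|^2+(\operatorname{Re}\Psi)^2 .
\end{align}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
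\textbf{Step 1:} We begin with the bounds. The bound on $\cL$ follows from \eqref{basic}. Next,
\[
(i\phi,\partial_\nu U_0)=\psi_1\rho\,\partial_\nu\theta-\psi_2\,\partial_\nu\rho ,
\]
with $|\rho\,\partial_\nu\theta|\lesssim(r+\e)^{-1}$ and $|\partial_\nu\rho|\lesssim\e^2(r+\e)^{-3}$. This gives the bound on $\cC$. Similarly,
\[
(i\partial_\nu U_0,\partial_{\nu'}U_0)=\rho\,(\partial_\nu\rho\,\partial_{\nu'}\theta-\partial_{\nu'}\rho\,\partial_\nu\theta).
\]
Near $b_j$, the part coming from $d_j\theta_j$ integrates exactly to the $j$th block of $\omega_0$. The rest is bounded by $C\int|\nabla\rho|\lesssim\e$. This proves \eqref{sympl}.

Let $V_j=f_je^{id_j\theta_j}$. On $B_{r_0}(b_j)$, the operator $e^{-iH_j}\cL e^{iH_j}$ is the planar linearization at $V_j$, which annihilates $\partial_{x_k}V_j$. Let $z_\nu=\e\,\partial_\nu U_0$, where $\nu$ refers to the $k$th coordinate of $b_j$. Then
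\[
z_\nu=-\e\,\chi(2r_j)e^{iH_j}\partial_{x_k}V_j+\e y_\nu .
\]
Here $y_\nu$ is $iU_0$ times a smooth real function with uniform bounds, plus a term that is $O(\e^2)$ in $C^1$. So $\|y_\nu\|\lesssim\e^{0-}$, and therefore
\begin{align}\label{zs}
\|z_\nu\|\lesssim1,\qquad\|\cL z_\nu\|_*\lesssim\e^{1-}.
\end{align}
By \eqref{sympl}, the matrix $(\cC_\nu z_{\nu'})$ is uniformly invertible.

\textbf{Step 2:} We prove coercivity under local conditions. Suppose that $\phi\in\cH$ is annihilated by the functionals
\[
\mathcal M_\nu\phi=\e^{-1}\int_{B_{R_*\e}(b_j)}(e^{iH_j}\partial_{x_k}V_j,\phi).
\]
On $\{r>5\e\}$ put $\Psi=\phi/U_0$. Define
\begin{gather*}
[\phi]^2=\int_{r>5\e}|\nabla\Psi|^2+\e^{-2}(\operatorname{Re}\Psi)^2,\\
K_j=\inf_{c\in\bR}\int_{B_{10\e}(b_j)}|\nabla(\phi-icU_0)|^2+\e^{-2}|\phi-icU_0|^2 .
\end{gather*}
Since $\Psi=0$ on $\partial\Omega$, the one dimensional Hardy inequality in the variable $\log(2r_0/r)$ and Poincar\'e's inequality give
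\begin{align}\label{hardy}
\int_{5\e<r<r_0}\frac{|\Psi|^2}{r^2\log^2(2r_0/r)}+\int_{r>r_0}|\Psi|^2\lesssim[\phi]^2 .
\end{align}
Given a small $\delta_0>0$, choose $r_1>0$ and a partition $\sum_{j=0}^N\chi_j^2=1$, both independent of $\e$, as follows. For $j\ge1$, the function $\chi_j$ equals $1$ on $B_{r_1}(b_j)$ and is supported in $B_{r_0}(b_j)$. Moreover $|\nabla\chi_j|\le\delta_0/(r\log(2r_0/r))$ on $\{r<r_0\}$ for all $j$. This is possible because $\int_0dr/(r|\log r|)$ diverges. We have the localization formula
\[
\la\cL\phi,\phi\ra=\sum_j\la\cL\chi_j\phi,\chi_j\phi\ra-\sum_j\int|\nabla\chi_j|^2|\phi|^2 .
\]
By \eqref{hardy}, the last sum is $\lesssim\delta_0^2[\phi]^2$. For $j\ge1$, the $j$th term of the first sum is $\gtrsim[\chi_j\phi]^2+K_j$, by \eqref{planar} and scaling.

On the support of $\chi_0$, the field $\mathbf A$ is smooth, and $|\mathbf A|^2-P$ and $1-\rho$ are $O(\e^2)$. So, by \eqref{transport}, the term $j=0$ is at least $\frac12[\chi_0\phi]^2$ for small $\e$. Since $\sum_j[\chi_j\phi]^2\ge[\phi]^2$, a small choice of $\delta_0$ gives
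\[
\la\cL\phi,\phi\ra\gtrsim[\phi]^2+\sum_jK_j .
\]
By \eqref{hardy}, $\int_{r>5\e}|\Psi|^2/r^2\lesssim|\log\e|^2[\phi]^2$. This controls $|\nabla\phi|$ outside the cores. Comparing on the annuli $\{5\e<r_j<10\e\}$, it also controls the optimal constants $c$ in $K_j$. Hence
\[
\|\phi\|^2\lesssim|\log\e|^2\la\cL\phi,\phi\ra .
\]

\textbf{Step 3:} We conclude. The matrix $(\mathcal M_\nu z_{\nu'})$ tends to a nonzero multiple of the identity. So any $\phi$ can be written as $\phi=\phi^\perp+\sum_\nu\lambda_\nu z_\nu$ with $\mathcal M\phi^\perp=0$. Applying $\cC$ gives $|\lambda|\lesssim|\cC\phi|+\e^{0-}\|\phi^\perp\|$. By \eqref{zs},
\[
\la\cL\phi,\phi\ra=\la\cL\phi^\perp,\phi^\perp\ra+O(\e^{1-})\big(\|\phi^\perp\|^2+|\cC\phi|^2\big).
\]
With Step 2, this proves \eqref{coercive}.

Finally, $iDU_0[c]=-\e\,\cC^*c$. We reduce \eqref{linear} to the case $y=0$ by subtracting a combination of the $z_\nu$, and we apply the Lax--Milgram theorem on $\ker\cC$. The bound on $\e|c|$ follows by testing the equation against the $z_\nu$.
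\end{proof}

\begin{lemma}\label{lem:holo}
Let $A$ be a Banach space valued holomorphic map on a ball centered at the origin, in the complexification of a real Banach space.

(a) Suppose that the radius is $s$, that $\|A\|\le\e^{-C}M$ on the ball, and that $\|A\|\le M$ at its real points. Then $\|A\|\le2M$ on radius $s|\log\e|^{-2}$, for small $\e$.

(b) Suppose that $\|A\|\le M$ on radius $\e^\kappa$, and that $\xi(s)$ is Gevrey of size $C\e^{2\kappa}$. Then $A(\xi(s))-A(0)$ is Gevrey of size $C'M\e^\kappa$.
\end{lemma}
\begin{proof}
(a) Let $\xi_1$ and $\xi_2$ be the real and imaginary parts of $\xi$. The function
\[
z\mapsto\log\Big\|A\Big(\xi_1+z\,\frac{s\,\xi_2}{4\|\xi_2\|}\Big)\Big\|
\]
is subharmonic on the upper half of the unit disc. The point that corresponds to $\xi$ lies on the imaginary axis at height $O(|\log\e|^{-2})$. The harmonic measure of the semicircle seen from that point has the same order, and the claim follows from the maximum principle.

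(b) For a small fixed $c>0$, the norm $\sum_jc^jj!^{-\sigma}\sup\|\partial_s^j\cdot\|$ is submultiplicative, and $\xi$ has norm $\lesssim\e^{2\kappa}$. The $p$-linear form in the Taylor series of $A$ has norm at most $M(e\,\e^{-\kappa})^p$. We sum over $p\ge1$.
\end{proof}
\end{appendices}

\end{document}
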